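# Near-Linear Rank Bounds for Depth-Three Identities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vanishing sums of products of linear polynomials arise in algebraic complexity, in the geometry of hyperplane arrangements and in latent class analysis. Dvir and Shpilka conjectured that a simple and minimal identity with $k$ terms involves only $O(k)$ independent linear forms. In characteristic zero, the best bound known to us is quadratic in $k$. We prove the bound $58k(1+\ln k)$, which confirms the conjecture up to a logarithmic factor. The bound holds more generally with $k$ replaced by one plus the transcendence degree of the ratios of the terms. Over an arbitrary field we obtain $O(k\log k\log(kd))$ for terms of degree at most $d$. One step of the proof is phrased using an analogue, for arbitrary arrangements of linear forms, of the separable indicator matrices that Gu and Xu introduced for restricted latent class models.

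## 1. Introduction and Motivation

A depth-three identity is an equation $f_1+\cdots+f_k=0$ in which every $f_i$ is a product of polynomials of degree one. Its rank is the number of independent linear forms that it involves. The question of how large the rank can be appears in several settings.

1. *Arithmetic circuits.* Rank bounds gave the first black-box identity tests for depth-three circuits with few product gates. They also control the uniqueness of the representations found by reconstruction algorithms [6, 11, 12].
2. *Hyperplane arrangements.* An identity describes a linear system with many members that split into hyperplanes. The rank is the number of variables on which the system depends. The case $k=3$ concerns pencils [15].
3. *Latent class analysis.* The generating function of a latent class model is a sum of products of linear polynomials. Two parameter values with the same response distribution therefore produce an identity [10].

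The problem is meaningful once common factors and vanishing subsums are excluded. Dvir and Shpilka [6] proved the first bound, $2^{O(k^2)}(\log d)^{k-2}$ for terms of degree $d$, and conjectured that the rank is $O(k)$. Kayal and Saxena [13] showed that the rank can grow with $d$ in positive characteristic, which left the conjecture for characteristic zero. Kayal and Saraf [12] obtained $k^{O(k)}$ over the reals. Saxena and Seshadhri [18] improved this to $3k^2$, and proved $3k^2\log_2(2d)$ over every field. Their reduction, combined with the Sylvester–Gallai theorems of [4], gives $O(k^2)$ over the complex numbers. To our knowledge, no subquadratic bound has been proved for general identities.

This paper proves a bound of order $k\log k$ in characteristic zero. The rank can be $k-1$, so the optimal exponent of $k$ is one. **We do not remove the logarithmic factor**, and the conjecture in its exact linear form is not proved here. We also show that the rank is controlled by a transcendence degree, whatever the number of terms.

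We phrase one step of the proof in the language of Gu and Xu [10]. They attach an indicator matrix $\Gamma$ to a restricted latent class model. When its columns are distinct, a shift of the parameters [19] and a lexicographic ordering make the matrix of marginal probabilities triangular. We define $\Gamma$ for arbitrary products of linear polynomials and show that its rows can be chosen, one after another, so that the columns become distinct.

Section 2 gives the setup and introduces the $\Gamma$-matrix. Section 3 contains the separability results, and Section 4 derives the rank bounds. Section 5 discusses what remains open. All proofs are in the Supplement.

## 2. Problem Setup, Examples and Limits of Existing Bounds

Let $\mathbb F$ be a field and let $L$ be the space of polynomials of degree at most one in $X_1,\ldots,X_n$. A *point* of a vector space is a subspace of dimension one, and a *line* is a subspace of dimension two. We write $a\in U$ when the point $a$ is contained in the subspace $U$.

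A *product* is a rational function
$$g=\gamma\prod_{a\in P}\ell_a^{\,e(a)},\qquad \gamma\in\mathbb F^\times,\quad e(a)\in\mathbb Z .$$
Here $P$ is a finite set of points of $L$ other than the constants, and $\ell_a$ spans $a$. A *term* is a product with nonnegative exponents. We write $h_j=1+1/2+\cdots+1/j$.

**Definition 2.1.** An identity $f_1+\cdots+f_k=0$ among terms is *simple* if the terms have no nonconstant common factor. It is *minimal* if no nonempty proper subsum vanishes. Its *rank* is the dimension, modulo constants, of the span of all linear factors. Its *transcendence degree* $\tau$ is that of $\mathbb F(f_1/f_k,\ldots,f_{k-1}/f_k)$ over $\mathbb F$.

For homogeneous factors this is the usual rank. Otherwise, counting the constants changes it by at most one. Clearly $\tau$ is at most the rank. The ratios sum to $-1$, so $\tau\le k-2$.

### 2.1. Examples

**Example 2.1 (A linear lower bound).** The identity $X_1+\cdots+X_{k-1}-(X_1+\cdots+X_{k-1})=0$ is simple and minimal for $k\ge3$, and has rank $k-1$.

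**Example 2.2 (Latent class models).** The marginal probabilities of a latent class model with binary responses are the coefficients of
$$\sum_\alpha p_\alpha\prod_j(1+\theta_{j,\alpha}X_j).$$
Each factor involves a single variable. For identities of this form a linear rank bound follows from the splitting theorem of Lovitz and Petrov [14]. Their argument uses the tensor product structure, which general identities lack.

### 2.2. Limits of Existing Works and the $\Gamma$-Matrix

The quadratic bound of [18] is obtained by matching the terms modulo a subspace. The construction proceeds in up to $k$ rounds, and each round may add order $k$ dimensions. We instead look for a single chain of subspaces that distinguishes all terms.

Let $O\subseteq L$ be a subspace containing the constants, and let $\mathbb F(O)$ be the field that it generates. A chain $F_1\subset\cdots\subset F_t$ of subspaces is *$O$-admissible* if $F_t\cap O=0$. For products $g_1,\ldots,g_s$ with exponents $e_1,\ldots,e_s$, define the $t\times s$ matrix
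$$\Gamma_{i,j}=\sum_{a\in P,\ a\in F_i}e_j(a).$$
Following [10], we call $\Gamma$ *separable* if its columns are distinct.

**Proposition 2.1.** *Let $\Gamma$ come from an $O$-admissible chain.*

*(a) If $\Gamma$ is separable, then $g_1,\ldots,g_s$ are linearly independent over $\mathbb F(O)$.*

*(b) If $\Gamma$ has rank $t$, then some $t$ of the $g_j$ are algebraically independent over $\mathbb F(O)$.*

In Example 2.2, let $\theta_j^+>0$ be the largest parameter of item $j$, and let $F_i$ be spanned by the factors $1+\theta_j^+X_j$ with $j\le i$. The rows of our matrix are then the partial sums of the rows of the indicator matrix in [10], and part (a) is the full-rank lemma of that paper. Eliminating terms by making their factors vanish is also standard for depth-three circuits [13, 18].

The difficulty for general forms is that a poor choice of one row can make all later rows useless.

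**Example 2.3.** Let $g_1=\prod_{j=1}^uX_j$ and $g_2=\prod_{j=1}^u(X_j+X_{u+1})$. The choice $F_1=\langle X_1\rangle$ separates them. If $F_1=\langle X_{u+1}\rangle$, then every subspace containing $F_1$ contains equally many factors of $g_1$ and $g_2$. No continuation separates them, however large $u$ is.

## 3. Separability Results for Systems of Linear Forms

It is convenient to keep only the linear forms and their exponent vectors.

**Definition 3.1.** A *system* $(L,O,P,W,m)$ consists of a finite-dimensional $\mathbb F$-space $L$, a subspace $O$, a finite set $P$ of points outside $O$, a finite-dimensional real space $W$, and a map $m:P\to W$. For $A\subseteq P$, a subspace $U\subseteq L$ and a subspace $Z\subseteq W$, put
$$\operatorname{rk}A=\dim(O+\operatorname{span}A)-\dim O,$$
$$m(U)=\sum_{a\in P,\ a\in U}m(a),\qquad S(Z)=\{a\in P:m(a)\notin Z\}.$$

Products $g_1,\ldots,g_s$ give a system with $W=\mathbb R^s$ and $m(a)=(e_1(a),\ldots,e_s(a))$. The rows of $\Gamma$ are then the vectors $m(F_i)$.

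Fix an integer $N\ge\max(|P|,1)$ and set
$$\kappa=\begin{cases}26,&\operatorname{char}\mathbb F=0,\\ 2+2\log_2N,&\text{otherwise,}\end{cases}\qquad c=2(\kappa+3).$$
Thus $c=58$ in characteristic zero, and $c=10+4\log_2N$ otherwise.

### 3.1. Separation under a Rank Condition

We use the following condition.

**(C1)** *Rank Growth Condition.* Every subspace $Z\subset W$ of codimension $j\ge1$ satisfies $\operatorname{rk}S(Z)\ge c\,j\,h_j$.

For products, (C1) says that any $j$ multiplicatively independent monomials in them together involve at least $cjh_j$ independent linear forms.

**Theorem 3.1.** *If a system with $\dim W=s$ satisfies (C1), then there is an $O$-admissible chain $F_1\subset\cdots\subset F_s$ such that $m(F_1),\ldots,m(F_s)$ is a basis of $W$.*

The proof distinguishes two cases. If a proper part of the system has the least rank per dimension of $W$, that part is set aside and treated last. Otherwise we find one point whose use as $F_1$ costs only $\kappa+3$ units of rank, for all subspaces $Z$ at once. This avoids the cancellation seen in Example 2.3.

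Proposition 2.1(b) gives an immediate consequence.

**Corollary 3.1.** *Products whose system satisfies (C1) are algebraically independent over $\mathbb F(O)$.*

### 3.2. Separation for Arbitrary Systems

When (C1) fails, it can be restored by enlarging $O$. For a subspace $O'\supseteq O$, let $W_{O'}$ be the span of the vectors $m(a)$ with $a\notin O'$.

**Theorem 3.2.** *For every system and every integer $q\ge1$, there is a subspace $O'\supseteq O$ with $\dim(O'/O)\le c\,q\,h_q$ that has the following property. Some $O'$-admissible chain of length $\min(q,\dim W_{O'})$ has linearly independent vectors $m(F_i)$.*

## 4. Rank Results for Depth-Three Identities

### 4.1. Rank Bounds

Our first result confines all algebraic relations among products to a small space of linear forms. In this section $N$ bounds the number of pairwise nonproportional linear factors. For $u\in\mathbb Z^s$, write $g^u=\prod_jg_j^{u_j}$.

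**Theorem 4.1.** *Let $g_1,\ldots,g_s$ be products that generate a field of transcendence degree $\tau$ over $\mathbb F$. There is a subspace $O\subseteq L$ containing the constants, of dimension at most $c(\tau+1)h_{\tau+1}$ modulo constants, with the following property. Any monomials $g^u$ that are pairwise nonproportional over $\mathbb F(O)$ are linearly independent over $\mathbb F(O)$.*

The main result follows.

**Theorem 4.2.** *A simple and minimal identity with $k$ terms and transcendence degree $\tau$ satisfies*
$$\tau\ \le\ \operatorname{rank}\ \le\ c\,(\tau+1)h_{\tau+1}\ \le\ c\,(k-1)h_{k-1}.$$
*In particular:*

*(a) in characteristic zero, the rank is at most $58(k-1)h_{k-1}\le58k(1+\ln k)$;*

*(b) over any field, if the terms have degree at most $d\geq 1$, the rank is at most $(10+4\log_2(kd))(k-1)h_{k-1}$.*

**Remark 4.1.** By Example 2.1, part (a) is within a factor $O(\log k)$ of optimal. Over $\mathbb F_2$ there are simple and minimal identities of rank $\Omega(k\log d)$ [16], so part (b) is also within a factor $O(\log k)$ of optimal when $d\ge k$. We have not optimized constants. Part (a) falls below $3k^2$ at about $k=100$.

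**Remark 4.2.** The bound in terms of $\tau$ does not involve the number of terms. Transcendence degree was used in [1] to construct hitting sets for such circuits. Theorem 4.2 shows that for simple and minimal identities in characteristic zero it agrees with the rank up to a logarithmic factor.

### 4.2. Applications

Assume here that $\operatorname{char}\mathbb F=0$. The *distance* between two terms is the dimension, modulo constants, of the span of the linear factors that remain in their ratio after cancellation. The uniqueness argument of Karnin and Shpilka [11] now needs a distance of order $k\log k$ in place of $k^2$.

**Corollary 4.1.** *Suppose the terms $f_1,\ldots,f_k$ have pairwise distances greater than $58(2k-1)h_{2k-1}$. Then $f_1+\cdots+f_k$ has no other representation as a sum of at most $k$ terms, up to order.*

The next result extends to linear systems of any dimension the fact that a pencil with three completely reducible members depends on boundedly many variables [15].

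**Corollary 4.2.** *Let $V$ be a space of homogeneous polynomials of dimension $u\ge2$ with no common factor. Suppose $V$ contains $u+1$ products of linear forms, any $u$ of which are linearly independent. Then, after a linear change of coordinates, $V$ involves at most $58\,u\,h_u$ variables.*

## 5. Discussion

We have reduced the gap in the Dvir–Shpilka conjecture from a factor of order $k$ to a factor of order $\log k$. The remaining factor enters at one place. In Case 2 of the proof of Theorem 3.1, a bounded loss of rank is shared among the $j$ directions still to be separated, and the shares $1/j$ add up to a harmonic sum. Removing $h_j$ from (C1) would prove the linear bound, but we do not know whether Theorem 3.1 then remains true.

Characteristic zero is used only in Lemma C.1. The results are structural. They do not improve the running time of black-box identity testing for a fixed number of terms, for which [17] avoids rank bounds altogether.

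---

# Supplement

Section A proves the results of Sections 2 and 3, and Section B those of Section 4. Section C proves the technical lemmas.

## Section A: Proofs of the Results in Sections 2 and 3

**Proof of Proposition 2.1.** (a) Choose a complement of $O$ in $L$ that contains $F_t$, and a basis of this complement adapted to the chain. Extend it to a basis of $L$ by a basis of $O$ that includes $1$. The basis vectors other than $1$ form a coordinate system.

Let $\gamma_1,\ldots,\gamma_t$ be positive integers and put $F_0=0$. Give weight $\gamma_i+\cdots+\gamma_t$ to each basis vector in $F_i\setminus F_{i-1}$, and weight zero to the others. For a nonzero polynomial, let $v$ be the least weight of its monomials. Then $v$ extends to a valuation on rational functions that vanishes on $\mathbb F(O)^\times$.

Every nonzero $\ell\in L$ has $v(\ell)=\sum_{i:\ell\in F_i}\gamma_i$. Hence $v(g_j)=\sum_i\gamma_i\Gamma_{i,j}$. Take $\gamma_i=M^{t-i}$ with $M$ large. These values are then ordered as the columns of $\Gamma$ are ordered lexicographically, so they are distinct. In a nontrivial linear combination over $\mathbb F(O)$, the summand of least valuation cannot cancel.

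(b) Choose $t$ linearly independent columns. Distinct monomials in the corresponding products have distinct columns, so they are linearly independent over $\mathbb F(O)$ by (a). ∎

We use three results of Edmonds [7]. For $x\in\mathbb R^P$ write $x(A)=\sum_{a\in A}x(a)$. Let $\phi$ be a monotone submodular function on the subsets of $P$ with $\phi(\varnothing)=0$. Call $x\ge0$ *$\phi$-feasible* if $x(A)\le\phi(A)$ for all $A$. Let $B(\phi)$ be the polytope of $\phi$-feasible vectors with $x(P)=\phi(P)$.

- **(F1)** If $\phi$ is a matroid rank function, then $B(\phi)$ is the convex hull of the indicator vectors of the bases. Every $\phi$-feasible vector is dominated by a member of $B(\phi)$.
- **(F2)** The maximum of $x(P)$ over vectors feasible for both $\phi_1$ and $\phi_2$ is $\min_A\{\phi_1(P\setminus A)+\phi_2(A)\}$.
- **(F3)** If $x$ minimizes $\langle\alpha,\cdot\rangle$ over $B(\phi)$, then $x(A)=\phi(A)$ for every sublevel set $A$ of $\alpha$.

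For a subspace $U$, we abbreviate $x(P\cap U)$ to $x(U)$. If $x$ is rk-feasible, call $U\supseteq O$ *tight* when $x(U)=\dim(U/O)$. In that case
$$x(U')-x(U)\le\dim(U'/U)\qquad\text{for every subspace }U'\supseteq U.\tag{A.1}$$

For $\ell\in P$ and $D\subseteq P$, let $M_\ell(D)$ be the number of points $a\in D\setminus\{\ell\}$ for which the line $\ell+a$ contains a point of $D\setminus\{\ell,a\}$. These are the points of $D$ that collide under projection from $\ell$.

**Lemma A.1.** *Every system has a vector $w\in B(\operatorname{rk})$ such that*
$$\sum_{\ell\in P}w(\ell)M_\ell(D)\le\kappa|D|\qquad\text{for all }D\subseteq P.$$

If $m(\ell)\ne0$, the *projected system* at $\ell$ is
$$L'=L/\ell,\qquad O'=(O+\ell)/\ell,\qquad W'=W/\langle m(\ell)\rangle .$$
Its points are the images of the points of $P$ outside $O+\ell$. The vector $m'$ of an image point is the sum of $m$ over its preimages in $P$, reduced modulo $m(\ell)$. Primes will indicate quantities in this system.

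**Lemma A.2.** *Let $s=\dim W\ge1$ and $\rho=(\operatorname{rk}P)/s>0$. Suppose that $m(a)\neq0$ for all $a\in P$, and that $\operatorname{rk}S(Z)\ge\rho\operatorname{codim}Z$ for all $Z\subseteq W$. Then there is $\ell\in P$ whose projected system satisfies*
$$\operatorname{rk}'S'(Z')\ge\rho\operatorname{codim}Z'-(\kappa+3)\qquad\text{for all }Z'\subseteq W'.$$

Both lemmas are proved in Section C.

**Proof of Theorem 3.1.** We use induction on $s$, the case $s=0$ being trivial. None of the systems below has more points than $P$, so $N$ and $c$ stay fixed. Delete the points with $m(a)=0$, which affects neither (C1) nor the conclusion. Put
$$\rho=\min_{Z\subsetneq W}\frac{\operatorname{rk}S(Z)}{\operatorname{codim}Z}.$$

*Case 1: the minimum is attained at some $Z\ne0$.* Let $j=\operatorname{codim}Z$ and $H=O+\operatorname{span}S(Z)$, so that $\dim(H/O)=\rho j$. Every point of $P$ outside $H$ has $m(a)\in Z$. Consider the two systems
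$$\text{outer: }(L,\,H,\,P\setminus H,\,Z,\,m),\qquad\text{inner: }(H,\,O,\,P\cap H,\,W/Z,\,m\bmod Z).$$

The inner system satisfies (C1), because $S(Z_1)\subseteq S(Z)\subseteq H$ whenever $Z_1\supseteq Z$.

For the outer system, let $Z_1\subset Z$ have codimension $i\ge1$ in $Z$, and put $\mu=\max(\rho,ch_{i+j})$. Since $S(Z_1)\supseteq S(Z)$, the rank of $S(Z_1)\setminus H$ modulo $H$ is
$$\operatorname{rk}S(Z_1)-\rho j\ \ge\ \mu(i+j)-\rho j\ \ge\ \mu i\ \ge\ c\,i\,h_i .$$
So the outer system also satisfies (C1).

By induction, there is an outer chain $K_1\subset\cdots\subset K_{s-j}=K$ with $K\cap H=0$ whose vectors form a basis of $Z$. There is also an inner chain $G_1\subset\cdots\subset G_j\subseteq H$ with $G_j\cap O=0$ whose vectors form a basis of $W/Z$.

No point of $H$ lies in $K$, so the vectors $m(K_i)$ are the same in the original system. Moreover $(K+G_i)\cap H=G_i$, which gives $m(K+G_i)\equiv m(G_i)$ modulo $Z$ and $(K+G_j)\cap O=0$. The required chain is
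$$K_1\subset\cdots\subset K\subset K+G_1\subset\cdots\subset K+G_j .$$

*Case 2: the minimum is attained at $Z=0$.* Then $\rho=(\operatorname{rk}P)/s\ge ch_s$. Take $\ell$ from Lemma A.2. For $1\le j\le s-1$ we have $j(h_s-h_j)\ge j/(j+1)\ge1/2$. Hence every $Z'\subset W'$ of codimension $j$ satisfies
$$\operatorname{rk}'S'(Z')\ \ge\ c\,j\,h_s-c/2\ \ge\ c\,j\,h_j .$$
By induction the projected system has a chain $F'_1\subset\cdots\subset F'_{s-1}$ as in the theorem.

Let $F_1=\ell$, and let $F_{i+1}$ be the preimage of $F_i'$. Then $F_s\cap(O+\ell)=\ell$, so $F_s\cap O=0$. Also, $m(F_1)=m(\ell)$ and $m(F_{i+1})$ reduces to $m'(F_i')$ modulo $m(\ell)$. These vectors form a basis of $W$. ∎

**Proof of Theorem 3.2.** Only finitely many subspaces $V\subseteq W$ are spanned by vectors $m(a)$. A generic linear map $\pi:W\to\mathbb R^q$ satisfies $\dim\pi V=\min(q,\dim V)$ for all of them. Put $\delta(O')=\dim\pi W_{O'}$, and choose $O'\supseteq O$ of largest dimension subject to
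$$\dim(O'/O)\le c\,h_q\,(q-\delta(O')).\tag{A.2}$$
The space $O$ itself satisfies (A.2), so the choice is possible.

Consider the system $(L,O',P\setminus O',\pi W_{O'},\pi m)$, and let $Z$ have codimension $j\ge1$ in $\pi W_{O'}$. The space $O''=O'+\operatorname{span}S(Z)$ is strictly larger than $O'$, and $\delta(O'')\le\delta(O')-j$. Since $O''$ violates (A.2),
$$\dim(O''/O')>c\,h_q\,j\ge c\,j\,h_j .$$
Thus (C1) holds. Theorem 3.1 gives an $O'$-admissible chain of length $\delta(O')$ whose vectors $\pi m(F_i)$ are linearly independent. The vectors $m(F_i)$ are then independent as well. ∎

## Section B: Proofs of the Results in Section 4

**Proof of Theorem 4.1.** Apply Theorem 3.2 with $q=\tau+1$ to the system of $g_1,\ldots,g_s$, starting from the space of constants. Call the resulting subspace $O$. The chain has length $t=\min(\tau+1,\dim W_O)$, and its matrix $\Gamma$ has rank $t$.

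Proposition 2.1(b) gives $t\le\tau$. Therefore $t=\dim W_O$, and the vectors $m(F_i)$, which lie in $W_O$, span it.

Suppose $g^u/g^{u'}\notin\mathbb F(O)$. Then some point $a\notin O$ has $\langle u-u',m(a)\rangle\ne0$. Hence $\langle u-u',m(F_i)\rangle\ne0$ for some $i$, so $g^u$ and $g^{u'}$ have different columns. Proposition 2.1(a) completes the proof. ∎

**Proof of Theorem 4.2.** Apply Theorem 4.1 to the ratios $f_i/f_k$. Partition the terms into classes under proportionality over $\mathbb F(O)$. The sum of a class is an $\mathbb F(O)$-multiple of any of its members, and representatives of different classes are linearly independent. So every class sums to zero.

By minimality there is only one class, and all ratios lie in $\mathbb F(O)$. By unique factorization, each linear factor outside $O$ has the same exponent in every term. By simplicity there is no such factor. The rank is therefore at most $c(\tau+1)h_{\tau+1}$.

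The other inequalities follow from $\tau\le\operatorname{rank}$ and $\tau\le k-2$. For (b), take $N=kd$. ∎

**Proof of Corollary 4.1.** Subtract a second representation from the first, and partition the resulting identity into minimal vanishing subsums. Each has at most $2k$ terms. After removal of its common factor, it has rank at most $58(2k-1)h_{2k-1}$.

Hence each subsum contains at most one $f_i$. A subsum containing some $f_i$ also contains a term of the second representation. There are at most $k$ such terms, so each of these $k$ subsums contains exactly one, and that term equals $f_i$. ∎

**Proof of Corollary 4.2.** The $u+1$ products satisfy a linear relation, unique up to scaling, in which no coefficient is zero. It is a minimal identity. It is simple because the products span $V$. Apply Theorem 4.2(a) with $k=u+1$. ∎

## Section C: Proofs of the Technical Lemmas

We begin with a weighted Sylvester–Gallai inequality. It uses the scaling of Barthe [2] and Forster [8], which was applied to collinear triples in [5]. It is close to the quadratic inequality for arrangements in [3]. We include a proof and claim no novelty for it.

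**Lemma C.1.** *Let $\operatorname{char}\mathbb F=0$ and let $y$ be rk-feasible. For every finite set $\mathcal L$ of lines,*
$$\sum_{\lambda\in\mathcal L}\Big(\tfrac12y(\lambda)^2-\sum_{a\in P\cap\lambda}y(a)^2\Big)\le y(P).$$

**Proof.** Let $r=\operatorname{rk}P$. Represent the points by nonzero vectors $v_a$ in $(O+\operatorname{span}P)/O\cong\mathbb F^r$. Their coordinates generate a field that embeds in $\mathbb C$, so we may take $v_a\in\mathbb C^r$ without changing any rank. By (F1), choose $y'\ge y$ in $B(\operatorname{rk})$.

For $t\in\mathbb R^P$ let $Y(t)=\sum_ae^{t_a}v_av_a^*$. The Cauchy–Binet formula and (F1) give, for some $\eta>0$,
$$\det Y(t)\ \ge\ \eta\max_{B\text{ a basis}}e^{t(B)}\ \ge\ \eta\,e^{\langle y',t\rangle}.$$
The smooth function $\log\det Y(t)-\langle y',t\rangle$ is thus bounded below, so its gradient takes arbitrarily small values.

Its partial derivatives are $\sigma_a-y'(a)$, where $\sigma_a=e^{t_a}v_a^*Y^{-1}v_a$. Let $u_a$ be the unit vector in the direction of $Y^{-1/2}v_a$. Then $\sum_a\sigma_au_au_a^*=I$. For any $\varepsilon>0$ we can therefore arrange that $\sum_ay(a)u_au_a^*\preceq(1+\varepsilon)I$. It follows that
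$$\sum_{a,b}y(a)y(b)|\langle u_a,u_b\rangle|^2\le(1+\varepsilon)\,y(P).\tag{C.1}$$

For a line $\lambda$, the positive semidefinite matrix $\sum_{a\in P\cap\lambda}y(a)u_au_a^*$ has rank at most two and trace $y(\lambda)$. The trace of its square is at least $y(\lambda)^2/2$. So the pairs $a\ne b$ on $\lambda$ contribute at least $y(\lambda)^2/2-\sum_{a\in P\cap\lambda}y(a)^2$ to the left side of (C.1). Distinct lines share no such pair. Sum over $\mathcal L$ and let $\varepsilon\to0$. ∎

**Proof of Lemma A.1 in characteristic zero.** Let $w$ be the vector of least Euclidean norm in $B(\operatorname{rk})$, the lexicographically optimal base of Fujishige [9]. Fix a nonempty $D\subseteq P$. Let $x$ be the corresponding vector for the restriction of rk to $D$, extended by zero to $P$.

*Step 1: the levels of $x$.* The vector $x$ minimizes $\langle x,\cdot\rangle$ over the base polytope of $D$. By (F3), $x(A)=\operatorname{rk}A$ for each of its sublevel sets $A$ in $D$. Every point has rank one, so $x>0$ on $D$. Let $\theta_1<\cdots<\theta_p$ be its values there, and put
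$$D_i=\{a\in D:x(a)\le\theta_i\},\qquad U_i=O+\operatorname{span}D_i,\qquad r_i=\operatorname{rk}D_i,$$
with $D_0=\varnothing$. Each $U_i$ is tight for $x$. By positivity $D\cap U_i=D_i$, and $|D_i\setminus D_{i-1}|=(r_i-r_{i-1})/\theta_i$.

The numbers $1/\theta_i$ decrease. Summation by parts therefore shows that, for $\Sigma_0=0$,
$$\Sigma_i\le Cr_i\ \text{ for all }i\quad\Longrightarrow\quad\sum_{i=1}^p\frac{\Sigma_i-\Sigma_{i-1}}{\theta_i}\le C|D|.\tag{C.2}$$

*Step 2: $w\le\theta_i$ on $P\cap U_i$.* Let $H=O+\operatorname{span}\{a\in P:w(a)\le\theta_i\}$. As in Step 1, $H$ is tight for $w$, and its points in $P$ are exactly those with $w\le\theta_i$. Suppose $A=D_i\setminus H$ is nonempty. Then, by feasibility of $x$ and by (A.1) for $w$,
$$\theta_i|A|\ge x(A)\ge\dim U_i-\dim(U_i\cap H)=\dim\big((U_i+H)/H\big)\ge w(A)>\theta_i|A|.$$
This is impossible, so $U_i\subseteq H$.

*Step 3: two types of collision.* Consider a point $\ell\in P$ and a line $\lambda$ through it that contains at least two points of $D\setminus\{\ell\}$. The *level* of $\lambda$ is the least $i$ with $\lambda\subseteq U_i$. At most one point of $\lambda$ lies in $U_{i-1}$. Put $A_\lambda=(D\cap\lambda)\setminus U_{i-1}$, so that $x=\theta_i$ on $A_\lambda$. The pair $(\ell,\lambda)$ has *type I* if $|A_\lambda\setminus\{\ell\}|=1$, and *type II* if $|A_\lambda\setminus\{\ell\}|\ge2$.

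A pair of type I contributes two points to $M_\ell(D)$, namely some $a\in A_\lambda$ and some $b\in U_{i-1}$. Then $\ell\in U_i\setminus U_{i-1}$, so $i$ is determined by $\ell$. Moreover $a\in(U_{i-1}+\ell)\setminus U_{i-1}$. By (A.1), there are at most $1/\theta_i$ such points $a$ for a given $\ell$. Apply (C.2) with $\Sigma_i=w(U_i)\le r_i$. The pairs of type I contribute at most $2|D|$ to $\sum_\ell w(\ell)M_\ell(D)$.

*Step 4: pairs of type II.* Let $z=x$ on $D$ and $z=w$ on $P\setminus D$. Then $z/2$ is rk-feasible. By Step 2, $z\ge w$ everywhere and $z\le\theta_i$ on $P\cap U_i$.

Fix a line $\lambda$ of level $i$ with $\nu=|A_\lambda|\ge2$, and write $\theta=\theta_i$ and $T=z(\lambda)\ge\nu\theta$. Then
$$Q(\lambda):=\tfrac12T^2-\sum_{a\in P\cap\lambda}z(a)^2\ \ge\ \tfrac12T(T-2\theta).$$
A pair $(\ell,\lambda)$ of type II has either $\ell\notin A_\lambda$, or $\ell\in A_\lambda$ and $\nu\ge3$. Summing over these $\ell$ gives
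$$\sum_\ell w(\ell)\,|A_\lambda\setminus\{\ell\}|\le\nu(T-\nu\theta)+\mathbf 1_{\nu\ge3}\,\nu(\nu-1)\theta\le2\nu(T-2\theta)\le\frac{4Q(\lambda)}{\theta}.$$
Each such pair contributes at most $|A_\lambda\setminus\{\ell\}|+1\le\frac32|A_\lambda\setminus\{\ell\}|$ points to $M_\ell(D)$. The weighted contribution of $\lambda$ is therefore at most $6Q(\lambda)/\theta_i$.

Let $\Sigma_i$ be the sum of $Q(\lambda)$ over these lines of level at most $i$. Lemma C.1, applied to the restriction of $z/2$ to $U_i$, gives $\Sigma_i\le4r_i$. By (C.2), the pairs of type II contribute at most $24|D|$. The total is at most $26|D|$. ∎

**Proof of Lemma A.1 over an arbitrary field.** Here any $w\in B(\operatorname{rk})$ works. The proof is a doubling argument, as in [16]. By (F1), it suffices to prove
$$\sum_iM_{\ell_i}(D)\le(2+2\log_2|D|)\,|D|$$
for nonempty $D$ and linearly independent points $\ell_1,\ldots,\ell_r$. Let $E_i=\ell_1+\cdots+\ell_i$ and $E_0=0$.

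A line through $\ell_i$ that is contained in $E_i$ has exactly one point in $E_{i-1}$. So at least half of the points counted on it lie in $E_i\setminus E_{i-1}$. Over all $i$, these lines contribute at most $2|D|$.

For the other lines, call two points $a,b\in D\setminus E_i$ *$i$-equivalent* if $E_i+a=E_i+b$. Each $i$-class is a union of $(i-1)$-classes. Mark a largest $(i-1)$-class in each $i$-class.

On a line through $\ell_i$ that is not contained in $E_i$, the points of $D\setminus\{\ell_i\}$ belong to one $i$-class and to distinct $(i-1)$-classes. Hence at least half of the counted points are in unmarked classes. The class of such a point at least doubles in size at step $i$. This can happen at most $\log_2|D|$ times for each point, so these lines contribute at most $2|D|\log_2|D|$. ∎

**Proof of Lemma A.2.** Put $r=\operatorname{rk}P=\rho s$ and $\phi(A)=\rho\dim\operatorname{span}m(A)$. The hypothesis implies that the vectors $m(a)$ span $W$, so $\phi(P)=r$.

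*Step 1: one weight vector for all subspaces.* For $A\subseteq P$ and $Z=\operatorname{span}m(A)$ we have $S(Z)\subseteq P\setminus A$. Hence $\operatorname{rk}(P\setminus A)+\phi(A)\ge r$. By (F2), the polytope $B(\operatorname{rk})\cap B(\phi)$ is nonempty. Let $x$ be its point of least Euclidean norm.

The normal cone of an intersection of polytopes is the sum of their normal cones. So $x=\alpha+\beta$, where $x$ minimizes $\langle\alpha,\cdot\rangle$ over $B(\operatorname{rk})$ and minimizes $\langle\beta,\cdot\rangle$ over $B(\phi)$. For real $t$, define
$$H_{<t}=O+\operatorname{span}\{a:\alpha(a)<t\},\qquad W_{<t}=\operatorname{span}\{m(a):\beta(a)<t\},$$
and define $H_{\le t}$ and $W_{\le t}$ in the same way. By (F3),
$$x(\{\alpha<t\})=\dim(H_{<t}/O),\qquad x(\{\beta<t\})=\rho\dim W_{<t}.\tag{C.3}$$
Since $x$ is feasible for both functions, it follows that
$$x(a)>0\quad\Longrightarrow\quad a\notin H_{<\alpha(a)}\ \text{ and }\ m(a)\notin W_{<\beta(a)}.\tag{C.4}$$

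*Step 2: the choice of $\ell$.* Given $\ell$ and $a\ne\ell$, a *partner* of $a$ is a point of $P\setminus\{\ell,a\}$ on the line $\ell+a$. Let $\Lambda(\ell)$ be the total $x$-weight of the points $a\neq\ell$ that have a partner $b$ with $x(b)\ge x(a)$. With $D^t=\{a:x(a)\ge t\}$,
$$\Lambda(\ell)\le\int_0^\infty M_\ell(D^t)\,dt .$$
Lemma A.1 gives
$$\sum_\ell w(\ell)\Lambda(\ell)\le\kappa\int_0^\infty|D^t|\,dt=\kappa r .$$
Since $w(P)=r$, some $\ell$ has $\Lambda(\ell)\le\kappa$. Fix this $\ell$.

*Step 3: most of the weight is protected from cancellation.* Suppose that $x(a)>0$ and that $a$ has a partner $b$ with $\alpha(b)<\alpha(a)=t$. Then $b\in H_{<t}$, while $a\notin H_{<t}$ by (C.4). Therefore $\ell\in H_{\le t}\setminus H_{<t}$, which determines $t$ from $\ell$.

All such points $a$ lie in $(H_{<t}+\ell)\setminus H_{<t}$. By (C.3) and (A.1), their total weight is at most one.

Discard these points, the points counted by $\Lambda(\ell)$, the point $\ell$, and the points of weight zero. The remaining set $G$ has
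$$x(G)\ge r-\kappa-2.\tag{C.5}$$
If $a\in G$, each partner $b$ has $x(b)<x(a)$ and $\alpha(b)\ge\alpha(a)$, and hence $\beta(b)<\beta(a)$. Let $\widetilde m(a)$ be the sum of $m$ over $a$ and its partners. Then
$$\widetilde m(a)-m(a)\in W_{<\beta(a)}\qquad(a\in G).\tag{C.6}$$

*Step 4: the rank after projection.* Fix $Z'\subseteq W'$ and let $Z\subseteq W$ be its preimage, which has the same codimension. Put
$$G_0=\{a\in G:\widetilde m(a)\in Z\}.$$

For each value $t$ of $\beta$, let $Z_t=(Z\cap W_{\le t})+W_{<t}$. If $a\in G_0$ and $\beta(a)=t$, then (C.6) gives $m(a)\in Z_t$. These points, together with the points having $\beta<t$, have total weight at most $\rho\dim Z_t$. By (C.3),
$$x(\{a\in G_0:\beta(a)=t\})\le\rho(\dim Z_t-\dim W_{<t})=\rho\big(\dim(Z\cap W_{\le t})-\dim(Z\cap W_{<t})\big).$$
The sum over $t$ telescopes, so $x(G_0)\le\rho\dim Z$.

A point of $G\setminus G_0$ either lies in $O+\ell$ or projects to a point of $S'(Z')$. Thus
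$$x(G\setminus G_0)\le\operatorname{rk}(G\setminus G_0)\le\operatorname{rk}'S'(Z')+1 .$$
Combining these two bounds with (C.5) gives
$$\operatorname{rk}'S'(Z')\ \ge\ r-\rho\dim Z-\kappa-3\ =\ \rho\operatorname{codim}Z'-(\kappa+3).\qquad∎$$
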